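\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\fmod}{mod}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
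\newcommand{\HH}{\mathsf{H}}

\title{\textbf{The telescope conjecture fails for every smooth projective variety of dimension at least four}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective variety of dimension at least four over an
algebraically closed field. We show that the derived category of
quasi-coherent sheaves on $X$ has a smashing subcategory which is not compactly
generated. Thus the naive telescope conjecture, which holds for all affine
varieties, fails for every such $X$, starting with $\mathbb{P}^4$. It also fails
for some surfaces and threefolds. A configuration of surfaces in $X$ exhibits
the derived category of cellular sheaves on an arbitrary finite two-dimensional
simplicial complex as a retract of a thick subcategory of $\Perf(X)$. For one
complex with nine vertices, Frolov's rank inequality then obstructs compact
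generation.
\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field, of any characteristic, and let $X$ be a
smooth connected projective variety over $k$. We write $\QCoh(X)$ for the derived
$\infty$-category of quasi-coherent sheaves and $\Perf(X)$ for its compact
objects. A localizing subcategory $\cS$ of a compactly generated stable category
is \emph{smashing} if its inclusion has a colimit-preserving right adjoint. Such
an $\cS$ is dualizable, and its compact objects are the compact objects of the
ambient category which it contains. The \emph{naive telescope conjecture} for the
ambient category asserts that every smashing subcategory is compactly generated.
No compatibility with tensor products is required.

\begin{theorem}\label{thm:main}
If $\dim X\geq 4$, then $\QCoh(X)$ has a smashing subcategory which is not
compactly generated.
\end{theorem}

\begin{theorem}\label{thm:low}
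The same conclusion holds for some smooth projective surfaces and for some smooth
projective threefolds over $k$.
\end{theorem}

The conjecture holds for commutative noetherian rings, hence for affine varieties
\cite{neeman}. It holds for hereditary rings, hence for $\mathbb{P}^1$ \cite{ks}.
On any variety, smashing \emph{tensor ideals} are compactly generated \cite{ajs};
see also \cite{antieau}. Keller's counterexample \cite{keller} uses a
non-noetherian commutative ring. Recently Frolov \cite{frolov} constructed a smooth
dualizable category which is not compactly generated, disproving
\cite[Conjecture~0.6]{ramzi}. He also announced a theorem, proposed by Efimov, that
the naive telescope conjecture fails for \emph{some} smooth proper category.
Theorem~\ref{thm:main} shows that, from dimension four on, it fails for all smooth
projective varieties.
\vspace{5pt}

We deduce this from a universality statement. Let $K$ be a finite simplicial
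complex of dimension at most two, and let $\cP$ be the poset of its nonempty
faces. Let $\Mod(K)$ be the category of functors from $\cP$ to vector spaces, and
let $\fmod(K)$ consist of those with finite-dimensional values. Its simple objects
$k_\sigma$ are indexed by the faces. The derived category
$D(K)=\operatorname{Fun}(\cP,D(k))$ is compactly generated by
$\Perf(K)=D^b(\fmod(K))$.

\begin{theorem}\label{thm:retract}
If $\dim X\geq4$, then for every such $K$ there are a thick subcategory
$\cT\subset\Perf(X)$ and exact functors
\[
 \Perf(K)\xrightarrow{\ \Phi\ }\cT\xrightarrow{\ \Psi\ }\Perf(K),
 \qquad \Psi\Phi\simeq\id .
\]
Consequently the poset of smashing subcategories of $D(K)$ embeds into that of
$\QCoh(X)$, by a map which preserves and reflects compact generation.
\end{theorem}

Section~2 constructs a complex $K_0$ for which the conjecture fails. The relation
$ut=t^2u$ and the rank inequality used there are Frolov's. The idea of encoding a
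presentation in a finite-dimensional algebra of global dimension two goes back to
Neeman, Ranicki and Schofield \cite{nrs}. Section~3 reduces
Theorem~\ref{thm:retract} to a statement about abelian categories. The main work is
in Sections~4 and~5, which construct the two functors, and Section~6 finishes the
proofs.

Orlov \cite{orlov} embeds any category with a full exceptional collection into
the derived category of a variety built for the purpose. Here $X$ is given, and
$\Phi$ is not fully faithful, because the sheaves we use move in $X$. The point
is that the relations of $\cP$ survive all their deformations, in the spirit of
Murphy's law \cite{vakil}. The construction needs surfaces of codimension at
least two, and it says nothing about $\mathbb{P}^2$ or $\mathbb{P}^3$.

\section{A simplicial complex with nine vertices}

Let $A=k[t^{1/2^n}:n\geq0]$, and let $R=\bigoplus_{i\in\mathbb{Z}}u^iA$ be the skew
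Laurent polynomial ring with $ut^q=t^{2q}u$. It is an Ore domain; let $Q$ be its
division ring of fractions. Sending all positive powers of $t$ to zero gives a
homomorphism $R\to k[u^{\pm1}]$. The following lemma is from
\cite[Section~5]{frolov}, where $k=\mathbb{Q}$. We recall the argument.

\begin{lemma}\label{lem:rank}
Let $C$ be a bounded complex of finitely generated free right $R$-modules. If
$C\otimes_Rk[u^{\pm1}]$ is acyclic, then so is $C\otimes_RQ$.
\end{lemma}

\begin{proof}
Let $B$ be a matrix over $R$ whose reduction $\overline B$ has linearly
independent columns over $k(u)$. Suppose that $Bc=0$ for a nonzero column $c$ over
$Q$. After clearing right denominators, $c=\sum_iu^ic_i$ with $c_i$ columns over
$A$. If $q$ is the least exponent of $t$ in the $c_i$, then $ct^{-q}$ has entries
in $R$, is killed by $B$, and has nonzero reduction. This is impossible.

Hence the rank over $Q$ of any matrix is at least the rank of its reduction over
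$k(u)$. Over $k(u)$, the ranks of the two differentials adjacent to $C^i$ add up
to the rank of $C^i$. Over $Q$ their sum cannot be smaller, so $C\otimes_RQ$ is
exact in degree $i$.
\end{proof}

Let $K_0$ have the ordered vertices
\[
 q_1<q_2<p_1<p_2<a<b<c<r_1<r_2 ,
\]
and put $x_1=a$, $x_2=b$. It is the union of the triangle $abc$ and, for
$\nu=1,2$, the five triangles
\begin{equation}\label{eq:bridge}
 p_\nu ab,\qquad p_\nu br_\nu,\qquad q_\nu p_\nu r_\nu,\qquad
 q_\nu cr_\nu,\qquad q_\nu x_\nu c .
\end{equation}
Call $p_\nu a$, $br_\nu$, $q_\nu p_\nu$, $cr_\nu$ and $q_\nu x_\nu$ the
\emph{unit} edges. Call the other edges \emph{small}.

We say that $M\in\Mod(K_0)$ is a \emph{diagram} if $M_\tau\to M_\sigma$ is
invertible whenever $\tau\subset\sigma$ have the same largest vertex. A diagram
has a map $\varphi_{ij}\colon M_i\to M_{ij}\cong M_j$ for every edge $i<j$, and
\begin{equation}\label{eq:triangle}
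 \varphi_{il}=\varphi_{jl}\varphi_{ij}\qquad\text{for every triangle }i<j<l .
\end{equation}
Conversely, spaces $M_i$ and maps satisfying \eqref{eq:triangle} define a diagram
by $M_\sigma=M_{\max\sigma}$.

Let $\cW$ be the category of diagrams in which $\varphi_{ij}$ is invertible on the
unit edges and zero on the small edges.

\begin{lemma}\label{lem:W}
The subcategory $\cW\subset\Mod(K_0)$ is closed under kernels, cokernels,
extensions, sums and products.
\end{lemma}

\begin{proof}
Only extensions need an argument. Let $0\to M'\to M\to M''\to0$ be exact, with
$M',M''\in\cW$. By the five lemma, $M$ is a diagram with invertible maps on the
unit edges. The map $\varphi_{ab}$ takes values in $M'_b$, and $\varphi_{bc}$ kills
$M'_b$. Thus $\varphi_{ac}=0$.

By \eqref{eq:bridge} and \eqref{eq:triangle}, any two consecutive maps in the list
\[
 \varphi_{ab},\quad\varphi_{p_\nu b},\quad\varphi_{p_\nu r_\nu},\quad
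 \varphi_{q_\nu r_\nu},\quad\varphi_{q_\nu c},\quad\varphi_{x_\nu c}
\]
differ by composition with an isomorphism. For $\nu=1$ the list ends with
$\varphi_{ac}$, so all its terms vanish. The same then holds for $\nu=2$. The two
lists contain all the small edges.
\end{proof}

\begin{proposition}\label{prop:K0}
The category $D(K_0)$ has a smashing subcategory which is not compactly generated.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:W}, the complexes with cohomology in $\cW$ form a stable
subcategory $D_\cW$ closed under limits and colimits. A full subcategory of a
presentable $\infty$-category which is closed under limits and filtered colimits
is reflective \cite{rs}. The kernel $\cS$ of the reflection is therefore smashing,
and $\cS^\perp=D_\cW$.

Put $g_1=u$ and $g_2=1$. Define a diagram $\mathbf{L}$ with $R$ at every vertex,
whose maps are left multiplication by
\begin{gather*}
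 \varphi_{ab}=\varphi_{bc}=\varphi_{p_\nu b}=t,\qquad \varphi_{ac}=t^2,\qquad
 \varphi_{p_\nu r_\nu}=g_\nu t,\qquad
 \varphi_{q_\nu r_\nu}=\varphi_{q_\nu c}=g_\nu tg_\nu^{-1},\\
 \varphi_{p_\nu a}=\varphi_{cr_\nu}=\varphi_{q_\nu x_\nu}=1,\qquad
 \varphi_{br_\nu}=g_\nu,\qquad \varphi_{q_\nu p_\nu}=g_\nu^{-1}.
\end{gather*}
The relations \eqref{eq:triangle} hold because $utu^{-1}=t^2$. The diagram
$\mathbf{L}\otimes_Rk[u^{\pm1}]$ lies in $\cW$, while $\mathbf{L}\otimes_RQ$ does
not.

Let $P\in\cS$ be compact. Represent it by a bounded complex of finite sums of
representable functors. Then $C=\Hom(P,\mathbf{L})$ is a bounded complex of
finitely generated free right $R$-modules, and
\[
 C\otimes_Rk[u^{\pm1}]=\RHom\bigl(P,\mathbf{L}\otimes_Rk[u^{\pm1}]\bigr)\simeq0 .
\]
Lemma~\ref{lem:rank} gives $\RHom(P,\mathbf{L}\otimes_RQ)\simeq0$. If $\cS$ were
compactly generated, $\mathbf{L}\otimes_RQ$ would lie in $\cS^\perp=D_\cW$, a
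contradiction.
\end{proof}

\section{Retracts}

In this section $Y$ is a smooth projective variety and $K$ is a finite simplicial
complex of dimension at most two.

\begin{lemma}\label{lem:transfer}
Let $\cT\subset\Perf(Y)$ be thick, and let $\Phi\colon\Perf(K)\to\cT$ and
$\Psi\colon\cT\to\Perf(K)$ be exact functors with $\Psi\Phi\simeq\id$. Extend them
to ind-completions. For a smashing subcategory $\cS\subset D(K)$, let
$\cS_Y\subset\QCoh(Y)$ be the localizing subcategory generated by $\Phi(\cS)$.
Then $\cS_Y$ is smashing and $\Psi(\cS_Y)=\cS$. Moreover, $\cS_Y$ is compactly
generated if and only if $\cS$ is.
\end{lemma}

\begin{proof}
We identify $\Ind(\cT)$ with a localizing subcategory of $\QCoh(Y)$; it contains
$\cS_Y$. The functor $\Phi\colon D(K)\to\QCoh(Y)$ preserves compact objects, so its
right adjoint $\Phi^R$ preserves sums. Hence
$\cS_Y^\perp=(\Phi^R)^{-1}(\cS^\perp)$ is closed under sums. Since $\cS_Y$ is
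generated by a set of objects, it is smashing.

The subcategory $\Psi^{-1}(\cS)\subset\Ind(\cT)$ is localizing and contains
$\Phi(\cS)$. Thus $\cS=\Psi\Phi(\cS)\subset\Psi(\cS_Y)\subset\cS$. Both functors
preserve colimits and compact objects. It follows that $\Phi$ takes compact
generators of $\cS$ to compact generators of $\cS_Y$, and that $\Psi$ takes
compact generators of $\cS_Y$ to compact generators of $\cS$.
\end{proof}

A subcategory $\cA\subset\Coh(Y)$ is \emph{wide} if it is full and closed under
kernels, cokernels and extensions. The bounded complexes with cohomology in $\cA$
then form a thick subcategory of $\Perf(Y)$.

\begin{proposition}\label{prop:lift}
Let $\cA\subset\Coh(Y)$ be wide, and let
\[
 \fmod(K)\xrightarrow{\ \Phi\ }\cA\xrightarrow{\ \Omega\ }\fmod(K)
\]
be exact $k$-linear functors with $\Omega\Phi\cong\id$. Let $\cT$ consist of the
bounded complexes with cohomology in $\cA$. Then the derived functor
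$\Phi\colon\Perf(K)\to\cT$ has an exact left inverse $\Psi$.
\end{proposition}

\begin{proof}
For each face $\sigma$, the functor $F\mapsto\Omega(H^0F)_\sigma$ on $\cT$ is
homological. Its extension $h_\sigma$ to $\Ind(\cT)$ by filtered colimits is
homological and preserves sums. By Brown representability there is
$E_\sigma\in\Ind(\cT)$ with
\[
 \Hom(F,E_\sigma)\cong h_\sigma(F)^*,
\]
naturally in $F$. By the Yoneda lemma, $\sigma\mapsto E_\sigma$ is a functor from
$\cP^{\mathrm{op}}$ to the homotopy category of $\Ind(\cT)$.

The nerve of $\cP$ has no nondegenerate simplices above dimension two. Choosing a
representative for each edge and a homotopy for each $2$-simplex therefore lifts
this functor to $\cP^{\mathrm{op}}\to\Ind(\cT)$. For $F\in\cT$ put
\[
 \Psi(F)_\sigma=\RHom(F,E_\sigma)^*.
\]
Then $\Psi$ is exact and $H^i\Psi(F)\cong\Omega(H^iF)$ in $\fmod(K)$, naturally in
$F$. In particular $\Psi$ takes values in $\Perf(K)$.

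The functor $\Psi\Phi$ preserves $\fmod(K)$ and is isomorphic to the identity
there. An exact functor on $\Perf(K)$ is determined by its restriction to the
additive category of projectives, of which $\Perf(K)$ is the stable envelope; see
\cite[Section~1.3.3]{lurie}. Hence $\Psi\Phi\simeq\id$.
\end{proof}

\section{A configuration of surfaces}

In Sections~4 and~5 we assume that $n=\dim X\geq4$. Fix a very ample line bundle
$L$ with
\begin{equation}\label{eq:L}
 H^i(X,L^{-j})=0\qquad\text{for all }i<n,\ j\geq1 .
\end{equation}
Any sufficiently high power of an ample bundle will do. The letters $v$, $e$, $f$
denote vertices, edges and triangles of $K$.

The intervals $I=[\tau,\sigma]$ of $\cP$ are the cells of the cubical barycentric
subdivision $K'$ of $K$. The cell $[\tau,\sigma]$ has dimension
$\dim\sigma-\dim\tau$, and the face relation is inclusion of intervals. We attach
to $I$ a subvariety $Z_I\subset X$ of dimension $2-\dim I$:
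\begin{itemize}
\item a surface $Z_\sigma$ to $[\sigma,\sigma]$;
\item a curve $D_{\tau\sigma}$ to $[\tau,\sigma]$, when $\tau$ is a facet of
$\sigma$;
\item a point $P_{vf}$ to $[v,f]$.
\end{itemize}
Let $B_\sigma$ be the union of the curves $D_{\tau\sigma}$ over the facets $\tau$ of
$\sigma$. Thus $B_v$ is empty.

\begin{lemma}\label{lem:config}
There are integers $m,d\geq1$ and smooth connected subvarieties $Z_I$ with the
following properties.
\begin{enumerate}
\item If $I\subset I'$, then $Z_{I'}\subset Z_I$. The points are distinct. Two
distinct curves meet only at those points $P_{vf}$ which are required to lie on
both, and have different tangent lines there.
\item Each curve is a complete intersection of divisors in $|L^m|$, and each
surface is a complete intersection of divisors in $|L^d|$.
\item For $\sigma\neq\tau$ the scheme $Z_\sigma\cap Z_\tau$ is finite, unless one
face is a facet of the other. If $\tau$ is a facet of $\sigma$, it agrees with
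$D_{\tau\sigma}$ outside a finite set.
\item The normal bundles of $D_{\tau\sigma}$ in $Z_\sigma$ and in $Z_\tau$ have
degree at most $-2$.
\item $H^i(X,\cI_{B_e}\otimes\omega_X\otimes L^{qd})=0$ for all edges $e$ and all
$i,q\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose distinct points $P_{vf}$. For $m\gg0$, take the curves to be general complete
intersections through their prescribed points. They are smooth, and they meet as
stated in (1).

Let $W_\sigma$ be the union of the curves $Z_I$ with $\sigma\in I$. If
$v\subset\sigma\subset f$, exactly two of these curves pass through $P_{vf}$.
Hence $W_\sigma$ has only nodes as singularities. For $d\gg0$, the sheaf
$\cI_{W_\sigma}\otimes L^d$ is globally generated and its sections embed
$X\setminus W_\sigma$. Let $Z_\sigma$ be cut out by $n-2$ general sections.

This surface is smooth, by the usual count (compare \cite{ka}). Outside
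$W_\sigma$, apply Bertini's theorem. At a smooth point of $W_\sigma$, the
differentials of the sections are $n-2$ vectors in a space of dimension $n-1$.
Their dependence is a condition of codimension two, so a general choice avoids it
along the whole curve. At each of the finitely many nodes they are $n-2$ general
vectors in a space of dimension $n-2$. The curves and surfaces are connected by
\eqref{eq:L} and the Koszul resolution.

Outside $W_\sigma$, a general $Z_\sigma$ meets a fixed subvariety in the expected
dimension. As $n\geq4$, it follows that every curve in $Z_\sigma\cap Z_\tau$ is a
common component of $W_\sigma$ and $W_\tau$. Such a component exists only when one
face, say $\tau$, is a facet of the other, and it is then $D_{\tau\sigma}$. At a
general point of this curve, the two tangent planes are general planes through its
tangent line. This proves (3).

For a curve $D$ of the configuration contained in one of the surfaces $Z$,
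\[
 \deg N_{D/Z}=\deg N_{D/X}-(n-2)\,d\deg L|_D .
\]
The curves were chosen before $d$. Hence (4) holds for $d\gg0$, and so does (5), by
Serre vanishing.
\end{proof}

Fix such a configuration, and orient the cells of $K'$. For $M\in\fmod(K)$, the
assignments $I\mapsto M_{\max I}$ and $I\mapsto M_{\max I}\otimes\cO_{Z_I}$ are
covariant in $I$. Their cellular cochain complexes are
\begin{equation}\label{eq:complexes}
 C^j(M)=\bigoplus_{\dim I=j}M_{\max I},\qquad
 \Phi^j(M)=\bigoplus_{\dim I=j}M_{\max I}\otimes\cO_{Z_I}.
\end{equation}
For the simple objects, the complexes $\Phi^\bullet(k_\sigma)$ are
\[
 \cO_{Z_v},\qquad
 \cO_{Z_e}\to\bigoplus_{v\subset e}\cO_{D_{ve}},\qquad
 \cO_{Z_f}\to\bigoplus_{e\subset f}\cO_{D_{ef}}\to\bigoplus_{v\subset f}\cO_{P_{vf}} .
\]
Here $B_e$ is a disjoint union of two curves, and $B_f$ is a triangle of curves with
nodes $P_{vf}$. So $\Phi^\bullet(k_\sigma)$ is a resolution of
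\[
 S_\sigma=\cO_{Z_\sigma}(-B_\sigma).
\]
By induction on length, every $\Phi^\bullet(M)$ has cohomology only in degree zero.
We obtain an exact functor
\[
 \Phi=H^0\Phi^\bullet\colon\fmod(K)\to\Coh(X),\qquad \Phi(k_\sigma)=S_\sigma .
\]

\begin{lemma}\label{lem:ext}
We have $\Hom(S_\sigma,S_\sigma)=k$, and $\Hom(S_\sigma,S_\tau)=0$ for
$\sigma\neq\tau$. If $\sigma\neq\tau$ and $\sigma$ is not a facet of $\tau$, then
$\Ext^1_X(S_\sigma,S_\tau)=0$.
\end{lemma}

\begin{proof}
The statements on $\Hom$ hold because the $S_\sigma$ are line bundles on distinct
smooth connected surfaces.

Let $\sigma\neq\tau$. The higher derived restrictions of $S_\sigma$ to $Z_\tau$ are
torsion sheaves, so they have no nonzero maps to $S_\tau$. By adjunction,
\[
 \Ext^1_X(S_\sigma,S_\tau)=\Ext^1_{Z_\tau}(S_\sigma|_{Z_\tau},S_\tau),
\]
with the underived restriction on the right. On a smooth surface, $\Hom$ and
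$\Ext^1$ from a sheaf of finite length to a line bundle vanish. This settles the
case in which $Z_\sigma\cap Z_\tau$ is finite.

In the remaining case $\tau$ is a facet of $\sigma$. Put $D=D_{\tau\sigma}$. The
kernel of $S_\sigma|_{Z_\tau}\to S_\sigma|_D$ has finite length, so our group is
\[
 \Ext^1_{Z_\tau}(S_\sigma|_D,S_\tau)
 =H^0\bigl(D,\ S_\sigma^{-1}|_D\otimes S_\tau|_D\otimes N_{D/Z_\tau}\bigr).
\]
The curve $D$ is a component of $B_\sigma$ and meets the other components in at
most two points. Thus $\deg S_\sigma^{-1}|_D\leq\deg N_{D/Z_\sigma}+2$. It is not a
component of $B_\tau$, so $\deg S_\tau|_D\leq0$. By Lemma~\ref{lem:config}(4), the
displayed line bundle has negative degree.
\end{proof}

Let $\cA\subset\Coh(X)$ consist of the iterated extensions of the $S_\sigma$, and let
$\cA_\sigma$ consist of the iterated extensions of a single $S_\sigma$. By the
first part of Lemma~\ref{lem:ext} and \cite[1.2]{ringel}, these are wide
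subcategories of finite length, whose simple objects are the sheaves $S_\sigma$
used to generate them. The functor $\Phi$ takes values in $\cA$.

\section{A left inverse}

The surfaces move in $X$, and the line bundles on them may move too, so $\cA$ is
much larger than the image of $\Phi$. We will recover an object of $\fmod(K)$ from
any $F\in\cA$ by taking cohomology. To allow $H^1(X,\cO_X)\neq0$, we twist by the
universal unipotent bundle.

Put $\cJ_0=\cO_X$. Given $\cJ_i$, let
\[
 0\to\cJ_i\to\cJ_{i+1}\to H^1(X,\cJ_i)\otimes\cO_X\to0
\]
be the extension whose connecting homomorphism is the identity. The sheaf
$\cJ=\varinjlim\cJ_i$ is flat, it has a nowhere vanishing section $1$, and
$H^0(X,\cJ)=k\cdot1$, $H^1(X,\cJ)=0$. For $G\in\Perf(X)$ write
\[
 \HH^i(G)=H^i(X,G\otimes\cJ).
\]
By \eqref{eq:L}, $\HH^i(L^{-j})=0$ for $i<n$ and $j\geq1$. For each curve or surface
$Z$ of the configuration, the Koszul resolution then gives
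\begin{equation}\label{eq:ideal}
 \HH^i(\cI_Z)=0\qquad\text{for }i\leq\dim Z .
\end{equation}
In particular $\HH^0(\cO_Z)=k\cdot1$, and $\HH^1(\cO_Z)=0$ if $Z$ is a surface.

The section $1$ defines a natural map of complexes
\begin{equation}\label{eq:unit}
 C^\bullet(M)\longrightarrow R\Gamma\bigl(X,\Phi^\bullet(M)\otimes\cJ\bigr).
\end{equation}
The complex $C^\bullet(k_\sigma)$ computes $H^*(\sigma,\partial\sigma)$. Its cohomology
is thus one-dimensional, and lies in degree $\dim\sigma$. Orient $\sigma$, and let
$\theta_\sigma\in\HH^{\dim\sigma}(S_\sigma)$ be the image of the corresponding generator.

\begin{lemma}\label{lem:theta}
We have $\HH^i(S_\sigma)=0$ for $i<\dim\sigma$, and $\theta_\sigma\neq0$. If
$\dim\sigma\leq1$, then $\theta_\sigma$ spans $\HH^{\dim\sigma}(S_\sigma)$.
\end{lemma}

\begin{proof}
Use the spectral sequence
$E_1^{a,b}=\HH^b(\Phi^a(k_\sigma))\Rightarrow\HH^{a+b}(S_\sigma)$. The map
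$C^a(k_\sigma)\to E_1^{a,0}$ is bijective for $a\leq1$ and injective for $a=2$.
Therefore $H^a(C^\bullet(k_\sigma))\to E_2^{a,0}$ is bijective for $a\leq1$ and
injective for $a=2$. Also $E_1^{0,1}=\HH^1(\cO_{Z_\sigma})=0$. Hence
$\HH^a(S_\sigma)=E_2^{a,0}$ for $a\leq1$, and $E_2^{2,0}$ injects into
$\HH^2(S_\sigma)$.
\end{proof}

\begin{lemma}\label{lem:exact}
For every face $\sigma$, the functor $\HH^{\dim\sigma}$ is exact on $\cA_\sigma$.
\end{lemma}

\begin{proof}
For a vertex this follows from $\HH^1(S_v)=0$. For a triangle it follows from
$\HH^1(S_f)=\HH^3(S_f)=0$. For an edge $e$, the functor $\HH^1$ is left exact on
$\cA_e$ and $\dim\HH^1(S_e)=1$. It remains to prove that
\begin{equation}\label{eq:dimension}
 \dim\HH^1(F)\geq\ell\qquad\text{for every }F\in\cA_e\text{ of length }\ell .
\end{equation}

We use the following observation twice. Let $E\to S$ be a morphism in $\Perf(X)$
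with cone $N$, and suppose that $\Hom(E,N[1])=0$. Then every $\ell$-fold extension
$F$ of $S$ is the target of a morphism $\widetilde F\to F$ which is an $\ell$-fold
extension of the morphism $E\to S$. Indeed, let $F'\to F\to S$ be a cofibre
sequence and suppose that $\widetilde F'\to F'$ has been constructed. Its cone is
an iterated extension of $N$. So the composite $E\to S\to F'[1]$ lifts to
$E\to\widetilde F'[1]$, and we take $\widetilde F$ to be the fibre of this lift.

Write $Z=Z_e$ and $B=B_e=D_1\sqcup D_2$. First apply the observation to the
surjection $\cI_B\to S_e$, whose cone is $\cI_Z[1]$. By the Koszul resolution,
$\cI_Z[2]$ is an iterated extension of the objects $L^{-qd}[q+1]$ with
$1\leq q\leq n-2$. Serre duality and Lemma~\ref{lem:config}(5) give
\[
 \Hom(\cI_B,L^{-qd}[q+1])
 =H^{n-q-1}(X,\cI_B\otimes\omega_X\otimes L^{qd})^*=0 .
\]
We obtain an $\ell$-fold extension $\widetilde F$ of $\cI_B$ and a map
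$\widetilde F\to F$, whose cone is an iterated extension of $\cI_Z[1]$. By
\eqref{eq:ideal}, $\HH^1(\widetilde F)\cong\HH^1(F)$.

Next apply the observation to $\widetilde F$ and the morphism $\cO_B[-1]\to\cI_B$,
whose cone is $\cO_X$. The hypothesis is $\Ext^2(\cO_B,\cO_X)=0$, which holds
because $B$ has codimension $n-1\geq3$. We obtain an exact sequence
\[
 0\to\widetilde F\to U\to G\to0,
\]
in which $U\to G$ is an $\ell$-fold extension of $\cO_X\to\cO_B$. Decompose
$G=G_1\oplus G_2$ according to supports. The kernel of $U\to G_i$ is an iterated
extension of $\cI_{D_i}$, so by \eqref{eq:ideal} the map
$\HH^0(U)\to\HH^0(G_i)$ is injective. Since $\HH^0(\cO_X)=k$ and $\HH^1(\cO_X)=0$,
we have $\dim\HH^0(U)=\ell$. Therefore
\[
 \dim\HH^1(\widetilde F)\geq\dim\HH^0(G_1)+\dim\HH^0(G_2)-\dim\HH^0(U)\geq\ell ,
\]
which proves \eqref{eq:dimension}.
\end{proof}

For a triangle, $\HH^2(S_f)$ is larger than the line spanned by $\theta_f$. We cut
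it down.

\begin{lemma}\label{lem:top}
There are an exact $k$-linear functor $\Omega_f$ from $\cA_f$ to finite-dimensional
vector spaces and a natural transformation $\HH^2\to\Omega_f$ such that the image of
$\theta_f$ is a basis of $\Omega_f(S_f)$.
\end{lemma}

\begin{proof}
The Grothendieck category $\Ind(\cA_f)$ is the category of left exact contravariant
functors on $\cA_f$, and its injective objects are the exact functors
\cite[Chapitre~II]{gabriel}. By Lemma~\ref{lem:exact}, $\HH^2(-)^*=\Hom(-,E')$ for an
injective object $E'$. A linear form on $\HH^2(S_f)$ which is nonzero on $\theta_f$
is a morphism $S_f\to E'$. Extend it to the injective hull $E$ of $S_f$, and put
$\Omega_f=\Hom(-,E)^*$. This functor is exact and $\dim\Omega_f(S_f)=1$. The map
$E\to E'$ induces the required transformation.
\end{proof}

Put $\Omega_v=\HH^0$ on $\cA_v$ and $\Omega_e=\HH^1$ on $\cA_e$.

\begin{proposition}\label{prop:inverse}
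There is an exact $k$-linear functor $\Omega\colon\cA\to\fmod(K)$ with
$\Omega\Phi\cong\id$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:ext}, every $F\in\cA$ has a unique filtration
$F=F^0\supset F^1\supset F^2\supset F^3=0$ with
\[
 F^j/F^{j+1}=\bigoplus_{\dim\sigma=j}F_\sigma,\qquad F_\sigma\in\cA_\sigma .
\]
Here $F^j$ is the largest subobject whose composition factors $S_\sigma$ all have
$\dim\sigma\geq j$. The functors $F\mapsto F^j$ are left exact and their lengths are
additive, so they are exact. Hence so are the functors $F\mapsto F_\sigma$.

The extensions $F^j/F^{j+2}$ define natural morphisms
\[
 \partial_{\tau\sigma}\colon F_\tau\to F_\sigma[1],\qquad\dim\sigma=\dim\tau+1 .
\]
By Lemma~\ref{lem:ext} they vanish unless $\tau\subset\sigma$. The composite of two
consecutive connecting morphisms of a filtration is zero. So, if $e$ and $e'$ are
the two edges between a vertex $v$ and a triangle $f$,
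\begin{equation}\label{eq:square}
 \partial_{ef}\partial_{ve}+\partial_{e'f}\partial_{ve'}=0
 \qquad\text{in }\Ext^2(F_v,F_f).
\end{equation}

Let $\varepsilon_{\tau\sigma}=\pm1$ be the incidence numbers of $K$. Set
$\Omega(F)_\sigma=\Omega_\sigma(F_\sigma)$. For a facet $\tau$ of $\sigma$, define
$\Omega(F)_\tau\to\Omega(F)_\sigma$ to be
\[
 \varepsilon_{\tau\sigma}\partial_{\tau\sigma}\colon
 \HH^{\dim\tau}(F_\tau)\to\HH^{\dim\sigma}(F_\sigma),
\]
followed by $\HH^2\to\Omega_\sigma$ if $\sigma$ is a triangle. Since
$\varepsilon_{ef}\varepsilon_{ve}=-\varepsilon_{e'f}\varepsilon_{ve'}$, equation
\eqref{eq:square} says that the squares of $\cP$ commute. Thus
$\Omega(F)\in\fmod(K)$. The functor $\Omega$ is exact by Lemmas~\ref{lem:exact}
and~\ref{lem:top}.

Finally let $F=\Phi(M)$. Then $F^j=\Phi(M^j)$, where $M^j\subset M$ is the part
supported on faces of dimension at least $j$. In particular
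$F_\sigma=M_\sigma\otimes S_\sigma$. By Lemmas~\ref{lem:theta} and~\ref{lem:top}, the
classes $\theta_\sigma$ give natural isomorphisms
\[
 M_\sigma\xrightarrow{\ \sim\ }\Omega(\Phi M)_\sigma .
\]
The map \eqref{eq:unit} respects the filtrations induced by the $M^j$, so it
commutes with their connecting morphisms. On $C^\bullet(M)$ this is the filtration
by the skeleta of $K$. Its connecting morphisms form the cellular differential of
$K$, whose components are $\varepsilon_{\tau\sigma}$ times the maps
$M_\tau\to M_\sigma$. The isomorphisms above are therefore compatible with the
structure maps.
\end{proof}

\section{Failure of the telescope conjecture}

\begin{proof}[Proof of Theorem~\ref{thm:retract}]
Apply Proposition~\ref{prop:lift} to the wide subcategory $\cA$ and the functor
$\Phi$ of Section~4, with $\Omega$ from Proposition~\ref{prop:inverse}. The statement
on smashing subcategories is Lemma~\ref{lem:transfer}.
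\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $K=K_0$ in Theorem~\ref{thm:retract}, and use Proposition~\ref{prop:K0}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
Let $V$ be the blow-up of $\mathbb{P}^2$ in four general points, with exceptional
curves $E_i$ and hyperplane class $H$. The line bundle $N=\cO(H-E_1-\dots-E_4)$
satisfies
\[
 R\Gamma(V,N)\simeq k[-1],\qquad R\Gamma(V,N^{-1})\simeq0 .
\]
So the exceptional pair $(\cO,N)$ defines a fully faithful functor from the bounded
derived category of the poset $\{0<1\}$ to $\Perf(V)$. It takes the simple objects
at $0$ and $1$ to $\cO$ and $N$.

Take the tensor product of nine copies of this functor, one for each vertex of
$K_0$. By the K\"unneth formula, it embeds the bounded derived category of the poset
of all subsets of the vertex set into $\Perf(V^9)$. The simple object at a subset
$\sigma$ goes to a line bundle $N_\sigma$. The nonempty faces of $K_0$ form a convex
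subposet, so extension by zero identifies $\fmod(K_0)$ with a Serre subcategory of
the representations of the larger poset. We obtain an exact functor
\[
 \Phi_0\colon\fmod(K_0)\to\Coh(V^9)
\]
which is bijective on $\Hom$ and $\Ext^1$. Its values are vector bundles filtered by
the $N_\sigma$.

Choose a very ample bundle $L$ on $V^9$ such that
$H^i(V^9,N_\sigma^{-1}\otimes N_\tau\otimes L^{-j})=0$ for all $\sigma,\tau$, all $i<18$
and all $j\geq1$. Let $Y\subset V^9$ be a smooth complete intersection of divisors in
$|L|$, of dimension two or three. By the Koszul resolution, restriction to $Y$ is
bijective on $\Hom$ and $\Ext^1$ between bundles filtered by the $N_\sigma$. Thus
$M\mapsto\Phi_0(M)|_Y$ is an equivalence from $\fmod(K_0)$ onto a wide subcategory of
$\Coh(Y)$. Let $\Omega$ be its inverse. Proposition~\ref{prop:lift},
Lemma~\ref{lem:transfer} and Proposition~\ref{prop:K0} now give a smashing
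subcategory of $\QCoh(Y)$ which is not compactly generated.
\end{proof}

\end{document}
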